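# The nilpotence order of β₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and let $\beta_1\in\pi_{2p^2-2p-2}S_{(p)}$ be the first element of positive even degree. We prove that $\beta_1^{p^2-p}=0$. This improves Toda's bound from the 1960s to the optimal one for $p\ge7$, and so determines the nilpotence order of $\beta_1$ at every odd prime. For $p\geq7$ we also determine the order of $\beta_1$ on the Smith–Toda complexes $V(n)$ with $n^2<2p-4$.

## 1. Introduction

Let $N(p)$ be the least $k$ such that $\beta_1^k=0$ in $\pi_*S_{(p)}$.

### Previous results

* Toda [T1, T2] proved that $\alpha_1\beta_1^p=0$, which gives $\beta_1^{p^2-p+1}=0$. See also [R2, §7.6] and the recent account in [A].
* $N(3)=6$ (Toda) and $N(5)=18$ (Ravenel [R2, §7.6]).
* Lee and Ravenel [LR] proved that $\beta_1^{p^2-p-1}\neq0$ for $p\ge7$.

For $p\ge 7$ these results leave open whether $\beta_1^{p^2-p}$ vanishes. To my knowledge this has not been decided for any such prime.

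### New results

**Theorem A.** *For every odd prime $p$, we have $\beta_1^{p^2-p}=0$ in $\pi_*S_{(p)}$. In the Adams–Novikov spectral sequence this power is killed by a differential $d_{2(p-1)^2+1}$.*

**Corollary.** *$N(p)=p^2-p$ for every odd prime $p\ne5$, while $N(5)=18$.*

The algebraic input is the following relation.

**Theorem B.** *In the Adams–Novikov $E_2$-term of the sphere, $\alpha_1\beta_{p/p}^{\,p-1}$ is divisible by $\beta_1$.*

We also strengthen the lower bound. A Smith–Toda complex $V(n)$ is a finite $p$-local spectrum with $BP_*V(n)=BP_*/(p,v_1,\dots,v_n)$, and $V(-1)$ is the sphere.

**Theorem C.** *Let $p\geq7$, and let $V(n)$ be a Smith–Toda complex with $n^2<2p-4$. Then $\beta_1^{p^2-p-1}$ is nonzero on the bottom cell of $V(n)$. Hence the self-map $\beta_1\wedge V(n)$ has nilpotence order exactly $p^2-p$.*

Theorem C covers $V(0),\dots,V(3)$ for all $p\ge7$, and the complexes $V(4)$ constructed in [A] for all $p\geq11$. The case $n=-1$ is the theorem of Lee and Ravenel, which we do not assume.

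### Method

We use the two parts of the small descent step in the method of infinite descent of Nakai and Ravenel [NR] (see also [R2, Chapter 7]).

The first is the identity $b_{1,j}=\langle h_{1,j},\dots,h_{1,j}\rangle$. In [NR, Theorem 6.11 and Appendix A] it turns chains of Quillen operations into long Cartan–Eilenberg differentials. We recast this mechanism as a statement about $(p-1)$-fold tensor powers and apply it *modulo $\beta_1$*. This proves Theorem B. Related differentials for the sphere appear in [R2, §§7.3–7.4], but we do not use those computations.

The second is that the interpolating comodule $BP_*\{1,t_1,\dots,t_1^{p-1}\}$ controls the kernel and cokernel of multiplication by $\beta_1$. In Toda's argument, $\beta_1^{p^2-p+1}$ is killed by $\alpha_1\beta_{p/p}^{p-1}$. Theorem B says that this source is divisible by $\beta_1$, and a vanishing line for the interpolating comodule lets us cancel that factor in homotopy.

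## 2. Notation and standard facts

Put $q=2p-2$. An element of internal degree $qw$ has *weight* $w$. Thus $v_i$ and $t_i$ have weight $u_i=(p^i-1)/(p-1)$. For a $BP_*BP$-comodule $M$ we write
$$\operatorname{Ext}^{s,w}(M)=\operatorname{Ext}^{s,qw}_{BP_*BP}(BP_*,M),$$
and we omit $M$ when $M=BP_*$. All our comodules are concentrated in nonnegative degrees divisible by $q$. Their Ext groups therefore vanish unless $w$ is an integer ("sparseness") and $w\ge s$.

We use the formulas
$$\eta_R(v_1)=v_1+pt_1,\qquad \eta_R(v_2)\equiv v_2+v_1z \pmod p,\qquad z:=t_1^p-v_1^{p-1}t_1 .$$
The element $t_1$ is primitive, and $z$ is primitive mod $p$. Let $\delta:\operatorname{Ext}^s(BP_*/p)\to\operatorname{Ext}^{s+1}$ be the connecting map, and let $\rho$ be reduction mod $p$. By the definition of the Greek letter elements, up to sign,
$$\alpha_1=\delta(v_1)=[t_1],\qquad \beta_1=\delta[z],\qquad \beta_{p/p}=\delta[z^p].$$
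The calculation of the 1-line and 2-line [MRW, Theorems 2.2 and 2.6] gives
$$\operatorname{Ext}^{1,1}=\mathbb Z/p\{\alpha_1\},\qquad \operatorname{Ext}^{2,p}=\mathbb Z/p\{\beta_1\},\qquad \operatorname{Ext}^{2,p^2}=\mathbb Z/p\{\beta_{p/p}\}.\tag{1}$$
We also use Toda's relation $\alpha_1\beta_1^p=0$ in $\pi_*S_{(p)}$.

## 3. Proof of Theorem B

Let $(A,\Gamma)$ be $(BP_*,BP_*BP)$ or its reduction mod $p$. For a homogeneous primitive $x\in\Gamma$, define the cobar 2-cocycle
$$\Phi(x)=-\sum_{0<i<p}\frac1p\binom pi\,x^i\otimes x^{p-i}.$$
Let $W_x=A\{e_0,e_1\}$ be the comodule with $\psi(e_0)=1\otimes e_0$ and $\psi(e_1)=1\otimes e_1+x\otimes e_0$. It is the extension classified by $\pm[x]$.

**Lemma 3.1.** *The inclusion $A\to W_x^{\otimes(p-1)}$, $1\mapsto e_0^{\otimes(p-1)}$, sends $[\Phi(x)]$ to zero in $\operatorname{Ext}^2$.*

*Proof.* For $0\le k\le p-1$, let $f_k$ be the average of the $\binom{p-1}{k}$ basic tensors having exactly $k$ factors $e_1$. These binomial coefficients are prime to $p$, and
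$$\psi(f_k)=\sum_i\binom ki x^i\otimes f_{k-i}.$$
Consider the cochain $y=\sum_{0<i<p}\frac1p\binom pi x^i\otimes f_{p-i}$. Put $K(a,b)=((a+b)^p-a^p-b^p)/p$, and encode $x^i\otimes x^j\otimes f_k$ by the monomial $a^ib^jc^k$. Then $dy$ is encoded by
$$K(b,c)-K(a+b,c)+K(a,b+c)=K(a,b).$$
Thus $dy=-\Phi(x)\otimes f_0$. ∎

For the rest of this section, $(A,\Gamma)$ is the mod $p$ Hopf algebroid. Its cohomology $H=\operatorname{Ext}^{*,*}(BP_*/p)$ is a graded-commutative ring.

**Lemma 3.2.** *Let $x\in\Gamma$ be primitive, and let $\theta\in H^2$ and $y_1,\dots,y_{p-1}\in H$ be homogeneous. If $[x]y_i\in\theta H$ for every $i$, then*
$$[\Phi(x)]\,y_1\cdots y_{p-1}\in\theta H.$$
*The case $\theta=0$ is allowed.*

*Proof.* Let $\mathcal D$ be the derived $\infty$-category of the Hopf algebroid, that is, the limit over $[s]\in\Delta$ of the derived categories of graded $\Gamma^{\otimes_A s}$-modules. It is stable, symmetric monoidal and $\mathbb F_p$-linear, with unit $\mathbf 1=A$. Maps $\mathbf 1\to M[s]$ compute $\operatorname{Ext}^s(M)$, and on $A$-free comodules the tensor product is the usual one. We suppress internal degree shifts; they are even and introduce no signs.

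Let $\eta:\mathbf 1\to Q$ be the cofiber of $\theta:\mathbf 1[-2]\to\mathbf 1$. A class $y\in H$ satisfies $\eta y=0$ exactly when $y\in\theta H$.

We first construct a multiplication on $Q$. The two-step filtration of $Q$ gives a $\Sigma_2$-equivariant filtration of $Q\otimes Q$ with quotients
$$\mathbf 1,\qquad \mathbf 1[-1]\oplus\mathbf 1[-1],\qquad \mathbf 1[-1]\otimes\mathbf 1[-1].$$
The transposition acts trivially on the first, interchanges the summands of the second, and acts by $-1$ on the third. Since 2 is invertible, the homotopy orbits of these quotients are $\mathbf 1$, $\mathbf 1[-1]$ and $0$. The filtered map $Q\otimes\mathbf 1\to(Q\otimes Q)_{h\Sigma_2}$ is therefore an equivalence. This gives $\mu:Q\otimes Q\to Q$ with $\mu(1\otimes\eta)=1$. Iterating, we obtain $\mu':Q^{\otimes(p-1)}\to Q$ with $\mu'\eta^{\otimes(p-1)}=\eta$.

Let $y_i$ have cohomological degree $s_i$. The obstruction to extending $\eta y_i:\mathbf 1\to Q[s_i]$ over $W_x$ is $\pm\eta([x]y_i)$, which vanishes by hypothesis. Choose extensions, tensor them together, and compose with $\mu'$. This shows that $\eta(y_1\cdots y_{p-1})$ factors through $\mathbf 1\to W_x^{\otimes(p-1)}$. By Lemma 3.1, its product with $[\Phi(x)]$ is zero. ∎

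We use two operations on $H$. The Bockstein $D=\rho\delta$ is a derivation with $D^2=0$. The $p$-th power map of the cosimplicial commutative $\mathbb F_p$-algebra $\Gamma^{\otimes_A\bullet}$ induces a ring endomorphism $F$ of $H$, which multiplies weights by $p$.

If $\tilde x\in BP_*BP$ lifts a primitive $x\in\Gamma$, then $\Delta(\tilde x^p)\equiv(\tilde x\otimes1+1\otimes\tilde x)^p \pmod{p^2}$. Hence
$$DF[x]=[\Phi(x)].\tag{2}$$

Put
$$h_0=[t_1],\quad h_1=Fh_0,\quad h=[z]=h_1-v_1^{p-1}h_0,\quad b=\rho\beta_1,\quad c=\rho\beta_{p/p}.$$
The cochain $v_1^{p-1}t_1$ is the reduction of the integral cocycle $(\eta_R(v_1^p)-v_1^p)/p^2$, so $\delta h=\delta h_1$. Therefore
$$\beta_1=[\Phi(t_1)]\ \text{ integrally},\qquad b=Dh=Dh_1,\qquad c=DFh=[\Phi(z)].\tag{3}$$

**Lemma 3.3.** *In $H$ we have $v_1h=0$ and $hc=b\cdot Fh$.*

*Proof.* The first relation holds because $d(v_2)=v_1z$. Applying $D$ to it gives $h_0h+v_1b=0$. Applying $F$ then gives
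$$h_1\cdot Fh+v_1^p\,Fb=0.$$
Now $D(v_1^p)=0$. Also $Fb=[\Phi(t_1^p)]=DFh_1$ by (2), so $DFb=0$. Applying $D$ once more therefore gives
$$h_1c=b\cdot Fh.$$
Finally, apply Lemma 3.2 with $x=z$, $\theta=0$ and all $y_i=v_1$. It gives $v_1^{p-1}c=0$, so $hc=h_1c$. ∎

*Proof of Theorem B.* Apply Lemma 3.2 with
$$x=z,\qquad\theta=b,\qquad y_1=v_1,\qquad y_2=\dots=y_{p-1}=c.$$
Lemma 3.3 verifies the hypotheses. Since $[\Phi(z)]=c$, we obtain $v_1c^{p-1}=yb$ for some $y\in H$. The map $\delta$ is linear over $\operatorname{Ext}^{*,*}$, so
$$\alpha_1\beta_{p/p}^{\,p-1}=\delta(v_1c^{p-1})=\delta(y)\,\beta_1 .\qquad∎$$

## 4. Multiplication by β₁ in high filtration

This section is the small descent argument of [NR] and [R2, Chapter 7], in the form we need. Let
$$X=BP_*\{1,t_1,\dots,t_1^{p-1}\}\subset BP_*BP.$$

**Lemma 4.1.** *$\operatorname{Ext}^{s,w}(X)=0$ if $w<(s-2)p^2/2$.*

*Proof.* These groups are finitely generated over $\mathbb Z_{(p)}$, so by Nakayama's lemma it suffices to treat $X/p$. Filter $BP_*/p$ by powers of the invariant ideal $(v_1,v_2,\dots)$, and filter each quotient by degree. This gives a filtration of $X/p$, finite in each degree, whose quotients are sums of nonnegative suspensions of $\bar X=X/(p,v_1,v_2,\dots)$. So it suffices to treat $\bar X$.

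The cobar complex of $\bar X$ is its cobar complex over the Hopf algebra
$$P=\mathbb F_p[t_1,t_2,\dots],\qquad \Delta t_i=\sum_j t_j\otimes t_{i-j}^{p^j}.$$
Filter $P$ multiplicatively, giving $t_i$ filtration $(2p)^i$. In the associated graded Hopf algebra every $t_i$ is primitive. As a coalgebra it is the tensor product of the coalgebras
$$P_{i,j}=\mathbb F_p\{t_i^{kp^j}:0\le k<p\},\qquad i\geq1,\ j\ge0.$$
The cohomology of $P_{i,j}$ is $\Lambda(h_{i,j})\otimes\mathbb F_p[b_{i,j}]$, with generators in bidegrees $(s,w)=(1,p^ju_i)$ and $(2,p^{j+1}u_i)$.

The associated graded of $\bar X$ is the factor $P_{1,0}$. So there is a spectral sequence converging to $\operatorname{Ext}(\bar X)$ that starts from
$$\bigotimes_{(i,j)\neq(1,0)}\Lambda(h_{i,j})\otimes\mathbb F_p[b_{i,j}].$$
Apart from the two exterior classes $h_{1,1}$ and $h_{2,0}$, each generator here has weight at least $p^2/2$ times its cohomological degree. The bound follows. ∎

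**Proposition 4.2.** *If $w<(s-2)p^2/2$, then*

* *$\beta_1:\operatorname{Ext}^{s-1,w-p}\to\operatorname{Ext}^{s+1,w}$ is surjective;*
* *$\beta_1:\operatorname{Ext}^{s,w-p}\to\operatorname{Ext}^{s+2,w}$ is injective.*

*Proof.* Let $X'=BP_*\{1,\dots,t_1^{p-2}\}$. There are exact sequences of comodules
$$0\to BP_*\to X\xrightarrow{d/dt_1}\Sigma^qX'\to0,\qquad 0\to X'\to X\to\Sigma^{(p-1)q}BP_*\to0 .$$
The composite of their connecting maps is multiplication by a class $e\in\operatorname{Ext}^{2,p}$. By Lemma 4.1,
$$\operatorname{Ext}^{s,w-1}(X)=0=\operatorname{Ext}^{s+1,w}(X).$$
The long exact sequences now give both assertions for $e$. By (1), $e$ is an integer multiple of $\beta_1$, so both assertions hold for $\beta_1$. ∎

## 5. The vanishing of $\beta_1^{p^2-p}$

### The filtered sphere

We keep track of Adams–Novikov filtrations using the filtered spectrum
$$\mathbb S_t=\operatorname{Tot}\big(\tau_{\ge t}(MU_{(p)}^{\wedge(\bullet+1)})\big),\qquad t\in\mathbb Z .$$
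It is a commutative algebra in filtered spectra, and we work in its stable symmetric monoidal category of modules. This is the construction of [GIKR], where only even $t$ are used. See [P] and [BHS] for the formulation by synthetic spectra.

Let $S^{n,s}$ be the shift of $\mathbb S$ representing $\pi_{n,s}Y=\pi_n(Y_{n+s})$. Bidegrees add under tensor product, and categorical suspension has bidegree $(1,-1)$. The structure maps of the filtration define $\tau\in\pi_{0,-1}\mathbb S$. We use the following standard properties.

**(F1)** $\mathbb S/\tau$ is a commutative algebra, and $\pi_{n,s}(\mathbb S/\tau)=\operatorname{Ext}^{s,(n+s)/q}$, compatibly with products up to sign. For a map $f$ into $\mathbb S$, we write $\bar f$ for its composite with $\mathbb S\to\mathbb S/\tau$.

**(F2)** The colimit functor $\operatorname{Re}$ to $p$-local spectra is exact and symmetric monoidal. It sends $S^{n,s}$ to $S^n_{(p)}$, and $\pi_n\operatorname{Re}Y$ is the colimit of the groups $\pi_{n,s}Y$ along $\tau$.

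**(F3)** For fixed $n$, $\pi_{n,s}\mathbb S=0$ when $s$ is large. This follows from the spectral sequence of the totalization, since $\operatorname{Ext}^{s,w}=0$ for $w<s$.

**(F4)** The spectral sequence of $\mathbb S$ is the Adams–Novikov spectral sequence. In particular, $\alpha_1$ and $\beta_1$ have lifts $\tilde\alpha\in\pi_{q-1,1}\mathbb S$ and $\tilde\beta\in\pi_{pq-2,2}\mathbb S$ that reduce to the Ext classes of the same names. If $f\in\pi_{*,*}\mathbb S$ and $\tau^{r-1}f=0$, then $\bar f$ is zero on the $E_{r+1}$-page.

**Lemma 5.1.** *Let $Y$ be built from finitely many cells $S^{aq,0}$. If $q\mid n+s$ and $s\le q$, then $\pi_{n,s}Y\to\pi_n\operatorname{Re}Y$ is injective.*

*Proof.* For $s'\le s$, the kernel of $\tau:\pi_{n,s'}Y\to\pi_{n,s'-1}Y$ is a quotient of $\pi_{n+1,s'-2}(Y/\tau)$. By (F1), this group vanishes unless $s'\geq2$ and $q\mid n+s'-1$. These two conditions cannot both hold: for $2\le s'\le s$, the difference $(n+s)-(n+s'-1)$ lies strictly between $0$ and $q$. ∎

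Define $C$ and $R$ by the cofiber sequences
$$S^{q-1,1}\xrightarrow{\tilde\alpha}\mathbb S\to C\xrightarrow{\pi}S^{q,0},\qquad S^{pq-2,2}\xrightarrow{\tilde\beta}\mathbb S\to R\xrightarrow{\partial}S^{pq-1,1}.$$
Put
$$m=p(pq-2),\qquad L=(p-1)m=q(p^3-p^2-p).$$
These are the stems of $\beta_1^p$ and $\beta_1^{p^2-p}$. We will extend a lift of $\beta_1^{p^2-p}$ over $R$ and show that the extension is null.

### Step 1. Extending $\beta_1^p$ over $C$

The element $\tau^q\tilde\beta^p\tilde\alpha\in\pi_{p^2q-3,3}\mathbb S$ realizes to $\alpha_1\beta_1^p=0$. It is therefore zero by Lemma 5.1. So $\tau^q\tilde\beta^p\in\pi_{m,2}\mathbb S$ extends to a map
$$g:\Sigma^{m,2}C\to\mathbb S .$$
The reduction $\bar g$ vanishes on the bottom cell. Hence $\bar g=x\circ\pi$ for some
$$x\in\pi_{m+q,2}(\mathbb S/\tau)=\operatorname{Ext}^{2,p^2}.$$
By (1), $x$ is a multiple of $\beta_{p/p}$.

### Step 2. Mapping $R$ into $C^{\otimes(p-1)}$

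We have $BP_*\operatorname{Re}C\cong W_{t_1}$. By (3) and Lemma 3.1, the image of $\beta_1$ in $\pi_{pq-2}\operatorname{Re}(C^{\otimes(p-1)})$ has Adams–Novikov filtration greater than 2. The remaining groups in this stem have $(s,w)=(2+aq,p+a)$ with $a\ge1$, and they vanish because $w<s$. So this image is zero.

By Lemma 5.1, $\tilde\beta$ maps to zero in $\pi_{pq-2,2}C^{\otimes(p-1)}$. The inclusion of the bottom cell therefore extends to
$$j:R\to C^{\otimes(p-1)}.$$
The composite $\pi^{\otimes(p-1)}j:R\to S^{(p-1)q,0}$ vanishes on the bottom cell. It thus equals $\gamma\circ\partial$ for some $\gamma\in\pi_{q-1,1}\mathbb S$. By (1), $\bar\gamma$ is a multiple of $\alpha_1$.

### Step 3. The composite is zero mod $\tau$

Let
$$f=g^{\otimes(p-1)}\circ j:\ \Sigma^{L,q}R\to\mathbb S .$$
Up to sign, its restriction to the bottom cell is $\tau^{(p-1)q}\tilde\beta^{p^2-p}$. By Steps 1 and 2,
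$$\bar f=\pm\,x^{p-1}\circ\pi^{\otimes(p-1)}\circ j=\pm\,(x^{p-1}\bar\gamma)\circ\partial .$$
The class $x^{p-1}\bar\gamma$ is a multiple of $\alpha_1\beta_{p/p}^{p-1}$. By Theorem B it is divisible by $\beta_1$, so it has the form $y\circ\Sigma\tilde\beta$ for a map $y$ into $\mathbb S/\tau$. Since $\Sigma\tilde\beta\circ\partial=0$, we get $\bar f=0$.

### Step 4. The composite is zero

We claim that
$$[\Sigma^{L,s}R,\mathbb S/\tau]=0\qquad\text{for all }s>q.\tag{4}$$
With $w=p^3-p^2+s/q$, the cofiber sequence defining $R$ gives an exact sequence
$$\operatorname{Ext}^{s-1,w-p}\xrightarrow{\beta_1}\operatorname{Ext}^{s+1,w}\to[\Sigma^{L,s}R,\mathbb S/\tau]\to\operatorname{Ext}^{s,w-p}\xrightarrow{\beta_1}\operatorname{Ext}^{s+2,w}.$$
By sparseness we may assume $s=aq$ with $a\geq2$. Then
$$\frac{(s-2)p^2}{2}-w=\big((a-1)(p-1)-1\big)p^2-a\ \ge\ 9(2a-3)-a\ >\ 0 .$$
So Proposition 4.2 proves (4).

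Put $M_s=[\Sigma^{L,s}R,\mathbb S]$, and consider the exact sequences
$$M_{s+1}\xrightarrow{\tau}M_s\to[\Sigma^{L,s}R,\mathbb S/\tau].$$
By (F3), $M_s=0$ for large $s$. By (4) and downward induction, $M_{q+1}=0$. Reduction mod $\tau$ is thus injective on $M_q$, and Step 3 gives $f=0$.

Restricting to the bottom cell, we obtain
$$\tau^{(p-1)q}\,\tilde\beta^{\,p^2-p}=0.\tag{5}$$
Applying $\operatorname{Re}$ gives $\beta_1^{p^2-p}=0$. This proves the first assertion of Theorem A. ∎

## 6. Sharpness

### Detection by Hopkins–Miller theory

Let $\mathbf E$ be Morava $E$-theory of height $p-1$, with residue field $\kappa=\mathbb F_{p^{p-1}}$. Let $G=C_p\rtimes C_{(p-1)^2}$ be the standard finite subgroup of the Morava stabilizer group. Write $I_k=(p,v_1,\dots,v_{k-1})$. We use the following results of Hopkins and Miller and of Ravenel [R1], as presented in [N, §§1–2].

**(H1)** For a finite spectrum $V$, the Adams–Novikov spectral sequence maps to the homotopy fixed point spectral sequence
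$$H^*(G;\mathbf E_*V)\Rightarrow\pi_*(\mathbf E^{hG}\wedge V).$$
On $E_2$ this is the natural map $\operatorname{Ext}(M)\to H^*(G;\mathbf E_*\otimes_{BP_*}M)$.

**(H2)** In positive cohomological degrees, $H^*(G;\mathbf E_*)$ agrees with $\kappa[\Delta^{\pm1},\beta]\otimes\Lambda(\alpha)$. The bidegrees $(s,w)$ of $\alpha,\beta,\Delta$ are $(1,1)$, $(2,p)$ and $(0,p(p-1))$.

**(H3)** The group $C_p$ acts trivially on $K_*=\mathbf E_*/I_{p-1}=\kappa[u^{\pm1}]$, and $t_1$ takes a generator of $C_p$ to a unit of $K_*$.

By (H2), if $s>0$ and $H^{s,w}(G;\mathbf E_*)\ne0$, then $w$ is an integer and
$$w\equiv e\pmod p,\qquad w\equiv\lceil s/2\rceil\pmod{p-1},\tag{6}$$
where $e\in\{0,1\}$ is the parity of $s$.

Consider the ring map
$$\lambda:\operatorname{Ext}(BP_*/I_{p-1})\to H^*(C_p;K_*).$$
By (H3), it sends $\alpha_1$ to a unit times the exterior generator $\chi\in H^1(C_p;\mathbb F_p)$. By (3), it sends $\beta_1$ and $\beta_{p/p}$ to units times $[\Phi(\chi)]$, which is the polynomial generator. Hence
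$$\lambda(\beta_1^k)\ne0\ \text{ for all }k,\qquad \lambda(\alpha_1\beta_{p/p}^{p-1})\neq0.\tag{7}$$

*End of the proof of Theorem A.* By (5) and (F4), $\beta_1^{p^2-p}$ is killed by some $d_r$ with $r\le(p-1)q+1$. By (7), its image in $H^*(G;\mathbf E_*)$ is nonzero. That image is therefore killed by some $d_{aq+1}$ with $aq+1\le r$. The source of this differential has odd filtration and weight $p^3-p^2-a$. By (6), $a\equiv-1\pmod p$. So $a=p-1$ and $r=2(p-1)^2+1$. ∎

### One vanishing group

**Lemma 6.1.** *Let $p\ge7$, $s_0=2p-5$ and $w_0=p^3-p^2-2p+1$. Then $\operatorname{Ext}^{s_0,w_0}(BP_*/I_{p-1})=0$.*

*Proof.* Since $w_0<u_{p-1}$, this group is $H^{s_0,w_0}(P)$, with $P$ as in Lemma 4.1. We use the May spectral sequence ([R2, §3.2]; these formulas are also recorded in [A, §2]). It is multiplicative, with
$$E_1=\Lambda(h_{ij})\otimes\mathbb F_p[b_{ij}].$$
The classes $h_{ij}$ and $b_{ij}$ have May filtrations $2i-1$ and $p(2i-1)$, and differentials lower May filtration. The $h_{1j}$ and $b_{1j}$ are permanent cycles, $d_1b_{ij}=0$, and, up to the signs of the terms,
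$$d_1h_{20}=h_{10}h_{11},\qquad d_1h_{21}=h_{11}h_{12},\qquad d_1h_{30}=h_{10}h_{21}+h_{20}h_{12},$$
$$d_{2p-1}b_{20}=h_{12}b_{10}-h_{11}b_{11}.$$

*The $E_1$-term.* Since $w_0<p^3$, only the nine generators appearing in these four formulas can occur. Since $w_0\equiv1\pmod p$ and $s_0$ is odd, a monomial of bidegree $(s_0,w_0)$ has the form
$$h_{i0}\,\omega\,b_{20}^k\,b_{11}^l\,b_{10}^m,\qquad i\in\{1,2,3\},\qquad \omega\in\{1,\ h_{11}h_{12},\ h_{11}h_{21},\ h_{12}h_{21}\}.$$
Let $\xi=0,1,p+1$ for $i=1,2,3$, and let $\epsilon=0,p,p+1,2p$ for the four choices of $\omega$. The cohomological degree gives $k+l+m=p-3$ if $\omega=1$, and $k+l+m=p-4$ otherwise. The weight condition then reads
$$\xi+\epsilon=\begin{cases}p+1+pm+l,&\omega=1,\\ 2p+1+pm+l,&\omega\ne1.\end{cases}$$
With $\zeta=h_{30}h_{12}h_{21}$, there are exactly five solutions:
$$h_{30}b_{20}^{p-3},\quad h_{30}h_{11}h_{21}b_{11}b_{20}^{p-5},\quad h_{30}h_{11}h_{12}b_{20}^{p-4},\quad h_{20}h_{12}h_{21}b_{20}^{p-4},\quad \zeta\, b_{10}b_{20}^{p-5}.$$

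*The $E_2$-term.* The differential $d_1$ preserves the polynomial factor of a monomial. It is nonzero on each of the first two monomials. On the span of the third and fourth, its kernel is one-dimensional and is spanned by $d_1(h_{30}h_{21}b_{20}^{p-4})$. So $E_2$ in this bidegree is spanned by $\zeta b_{10}b_{20}^{p-5}$.

*The last class.* The class $\zeta$ is a permanent cycle. Indeed, the only monomials of cohomological degree 4 and the same weight are $h_{30}h_{12}b_{20}$ and $h_{30}h_{21}b_{11}$, and both have larger May filtration than $\zeta$. Thus the last class survives to $E_{2p-1}$, and
$$d_{2p-1}(\zeta b_{10}b_{20}^{p-5})=\pm(p-5)\,\zeta h_{11}b_{10}b_{11}b_{20}^{p-6}.$$
The target is not a $d_1$-boundary, because no exterior monomial of degree 3 has the weight $1+3p+3p^2$ of $\zeta h_{11}$. It is not hit on an intermediate page, because the only available source survives to $E_{2p-1}$. So this differential is nonzero, and the group vanishes. ∎

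### Proof of Theorem C

Let $V=V(n)$ and $k=p^2-p-1$. The hypotheses imply $n<p-1$, so $p,v_1,\dots,v_n$ is a regular sequence in $\mathbf E_*$, and $I_{n+1}\subset I_{p-1}$.

Suppose that $\beta_1^k$ vanishes in $\pi_*V$. By (7), it is nonzero on the $E_2$-pages of both spectral sequences in (H1). In the Adams–Novikov spectral sequence we therefore have
$$\beta_1^k=d_r(y)$$
for some $y$ and $r$. Sparseness and $r\le2k$ give $r\le(p-1)q+1$. In the homotopy fixed point spectral sequence, the image of $\beta_1^k$ is killed by a nonzero $d_{r'}$ with $r'\le r$.

Let $(s,w)$ be the bidegree of the source of this $d_{r'}$. Then $s\geq2p-5>0$. By the long exact sequences for $p,v_1,\dots,v_n$, the group $H^{s,w}(G;\mathbf E_*/I_{n+1})$ has a filtration whose quotients are subquotients of the groups
$$H^{\,s+|T|,\ w-\sum_{i\in T}u_i}(G;\mathbf E_*),\qquad T\subset\{0,\dots,n\}.\tag{8}$$
The term for $T=\varnothing$ is the image of $H^{s,w}(G;\mathbf E_*)$. In particular $w$ is an integer. So $r'=aq+1$ with $1\le a\le p-1$, and
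$$(s,w)=(2k-aq-1,\ kp-a).$$

Suppose that the group (8) is nonzero. Let $j$ be the number of positive elements of $T$, and let $e$ be the parity of $|T|-1$. We have $u_i\equiv1\pmod p$ for $i>0$, so the first congruence in (6) gives $p\mid a+j+e$. Since $0<a+j+e<2p$,
$$a+j+e=p.$$
We also have $u_i\equiv i\pmod{p-1}$, so the second congruence in (6) gives
$$a+\sum_{i\in T}i+\lfloor |T|/2\rfloor\equiv0\pmod{p-1}.$$
Substituting $a=p-j-e$, we find
$$\lceil |T|/2\rceil+\sum_{i\in T,\ i>0}(i-1)\equiv0\pmod{p-1}.$$
If $T\neq\varnothing$, the left side lies between $1$ and $(n^2+2)/2$, which is less than $p-1$. This is impossible. Hence $T=\varnothing$ and $a=p-1$.

It follows that $r'=r$ and $(s,w)=(s_0,w_0)$. Moreover, $H^{s_0,w_0}(G;\mathbf E_*/I_{n+1})$ is spanned over $\kappa$ by the image of $\alpha\beta^{p-3}\Delta^{p-1}$. Since $r'=r$, a representative of $y$ in $\operatorname{Ext}^{s_0,w_0}(BP_*/I_{n+1})$ maps to a nonzero multiple of this class.

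The class $\alpha\beta^{p-3}\Delta^{p-1}$ has nonzero image in $H^*(C_p;K_*)$. Indeed, by (H2), $\alpha_1\beta_{p/p}^{p-1}$ maps to a scalar multiple of $\beta^2\cdot\alpha\beta^{p-3}\Delta^{p-1}$, and (7) applies. Therefore $y$ has nonzero image in $H^*(C_p;K_*)$.

But this map factors through $\operatorname{Ext}^{s_0,w_0}(BP_*/I_{p-1})$, which is zero by Lemma 6.1. This contradiction shows that $\beta_1^{p^2-p-1}\ne0$ in $\pi_*V$. Theorem A gives the matching upper bound. ∎

The Corollary follows from Theorems A and C for $p\ge7$, together with the known values of $N(3)$ and $N(5)$.

## References

[A] V. Angeltveit, *The Smith–Toda complex V(4) exists for p ≥ 11*, arXiv:2610.23215.

[BHS] R. Burklund, J. Hahn and A. Senger, *On the boundaries of highly connected, almost closed manifolds*, Acta Math. 231 (2023).

[GIKR] B. Gheorghe, D. Isaksen, A. Krause and N. Ricka, *ℂ-motivic modular forms*, J. Eur. Math. Soc. 24 (2022).

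[LR] C.-N. Lee and D. C. Ravenel, *On the nilpotence order of β₁*, Math. Proc. Cambridge Philos. Soc. 115 (1994).

[MRW] H. R. Miller, D. C. Ravenel and W. S. Wilson, *Periodic phenomena in the Adams–Novikov spectral sequence*, Ann. of Math. 106 (1977), 469–516.

[N] L. S. Nave, *On the nonexistence of Smith–Toda complexes*, arXiv:math/9810178. See also *The Smith–Toda complex V((p+1)/2) does not exist*, Ann. of Math. 171 (2010).

[NR] H. Nakai and D. C. Ravenel, *The method of infinite descent in stable homotopy theory II*, New York J. Math. 30 (2024), 231–269.

[P] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. 232 (2023).

[R1] D. C. Ravenel, *The non-existence of odd primary Arf invariant elements in stable homotopy*, Math. Proc. Cambridge Philos. Soc. 83 (1978).

[R2] D. C. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, 2nd ed., AMS Chelsea, 2004.

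[T1] H. Toda, *An important relation in homotopy groups of spheres*, Proc. Japan Acad. 43 (1967).

[T2] H. Toda, *Extended p-th powers of complexes and applications to homotopy theory*, Proc. Japan Acad. 44 (1968).
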